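# Optimal damping of oscillatory integrals and the affine Stein–Tomas inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sogge and Stein showed that a smooth measure on a hypersurface in $\mathbb R^{d+1}$, weighted by the power $2d$ of the Gaussian curvature, has the optimal Fourier decay $|\xi|^{-d/2}$. We determine the critical power for every $d\ge2$. It is $\max(1,d/2-1)$ for smooth hypersurfaces and exactly half of this for smooth convex hypersurfaces. We also prove, in every dimension, the endpoint Stein–Tomas inequality with affine surface measure for convex hypersurfaces of finite type. For convex polynomials the inequality is global, with a constant depending only on the dimension and the degree.

## 1. Introduction

Let $d\ge2$, let $B_L\subset\mathbb R^d$ be the open ball of radius $L$ about $0$, and let $B=B_1$. Let $\Phi$ be real-valued and smooth near $\overline B$, and put $K=\det D^2\Phi$. We say that a weight $w$ *gives optimal decay* if, for every $\psi\in C_c^\infty(B)$,
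$$
\Big|\int e^{i(y\cdot x+\lambda\Phi(x))}w(x)\psi(x)\,dx\Big|\le CR^{-d/2},\qquad R=|y|+|\lambda|\ge2. \tag{1}
$$
The Gaussian curvature of the graph of $\Phi$ is $K$ times a smooth positive function. Statements about $w=|K|^z$ are therefore statements about curvature-damped measures on hypersurfaces.

Uniform stationary phase estimates, such as that of Lee and Oh [LO1], control oscillatory integrals when $|K|$ is bounded below. Two long-standing problems ask what survives when $K$ vanishes.

**The Sogge–Stein problem.** Which powers $|K|^z$ give optimal decay? The following was known.

- For arbitrary smooth $\Phi$, the power $2d$ suffices [SS].
- For $d=2$, Ikromov and Muranov solved the problem for special classes of analytic surfaces [IM, M1]. The upper bound $3/2$ for the critical power is stated in [M2].
- For convex $\Phi$ of finite type, the power $(d+3)/2$ suffices [CM]. Cowling, Disney, Mauceri and Müller [CDMM] treated sufficiently smooth weights $0\le w\le K^{1/2}$. They also showed that $K^{1/2}$ itself can fail when $d\ge5$.
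- For convex *analytic* $\Phi$ of finite type, Lee and Oh [LO2] proved (1) for $\operatorname{Re}z=1/2$ when $d=2,3$, and with a logarithmic loss when $d=4$. They note that the order of damping needed in general is not understood.

Here *finite type* means that for each $x\in\overline B$ and each unit vector $e$, some derivative $\partial_e^k\Phi(x)$ with $k\ge2$ is nonzero.

**The $L^2$ affine restriction problem.** For which $\Phi$ does
$$
\int_B|\widehat f(x,\Phi(x))|^2\,|K(x)|^{\frac1{d+2}}\,dx\le C\|f\|_{L^p(\mathbb R^{d+1})}^2,\qquad p=\frac{2(d+2)}{d+4}, \tag{2}
$$
hold? Sjölin [Sj] settled the case of convex curves, and there are results for surfaces of revolution (see [CZ, CKZ, St]). For $d=2$, Li [Li] proved (2) for all smooth $\Phi$ with exponent $1/4+\varepsilon$. He left open whether the loss is needed for convex surfaces of finite type. Lee and Oh [LO2] obtained (2) for convex analytic $\Phi$ of finite type when $d=2,3$.

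### New results

Put
$$s_d=\max\{1,\ d/2-1\}.$$

**Theorem 1.** *Let $\Phi$ be smooth.*

*(a) $|K|^z$ gives optimal decay whenever $\operatorname{Re}z>s_d$.*

*(b) If $\Phi$ is real-analytic, the same holds for $\operatorname{Re}z=s_d$, with an extra factor $\log R$ when $d=4$.*

*(c) In every dimension, $K^2$ gives optimal decay. If $\Phi$ is real-analytic, so does the signed weight $K$.*

*(d) If $0<\operatorname{Re}z<s_d$ and $z$ is not an even integer, then $|K|^z$ fails to give optimal decay for some quartic polynomial $\Phi$.*

**Theorem 2.** *Let $\Phi$ be smooth and convex.*

*(a) $K^z$ gives optimal decay whenever $\operatorname{Re}z>s_d/2$.*

*(b) If $\Phi$ is of finite type and $d=2,3$, the same holds for $\operatorname{Re}z=1/2$.*

*(c) If $0<\operatorname{Re}z<s_d/2$ and $z$ is not an integer, then $K^z$ fails to give optimal decay for some convex polynomial $\Phi$.*

In both theorems, for fixed $\operatorname{Re}z$, the constants grow at most polynomially in $|\operatorname{Im}z|$.

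**Theorem 3.** *Let $\Phi$ be smooth and convex.*

*(a) If $\Phi$ is of finite type, then (2) holds.*

*(b) If $\Phi$ is a convex polynomial on $\mathbb R^d$, then (2) holds with $B$ replaced by $\mathbb R^d$, and $C$ depends only on $d$ and $\deg\Phi$.*

*(c) With no type assumption, (2) holds with exponent $\frac1{d+2}+\varepsilon$ for every $\varepsilon>0$.*

We do not settle the remaining cases on the critical lines in Theorems 1 and 2. Nor do we prove (2) for nonconvex $\Phi$.

### Methods

Theorem 1 starts from the wave packet argument of [LO1], with packets that shrink near the zeros of $K$. The decisive estimate is (7), which gains two powers of the packet size.

The usual route to (2) is optimal decay for $K^{1/2+it}$, and this is false for $d\ge5$. We instead use the positivity of $|\widehat f|^2$ to replace the weight by a different smooth majorant at each time scale. The majorants are exactly monotone in the scale, so the errors made in passing between scales have a sign and can be discarded.

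## 2. Tools

We use two elementary facts. First, if $Q\subset Q'$ are balls of radius comparable to $1$, then Taylor's formula and the equivalence of norms on polynomials give
$$
\|g\|_{C^m(Q')}\lesssim\int_Q|g|+\sup_{Q'}|D^mg|. \tag{3}
$$
Second, if $g\ge0$ and $\|g\|_{C^2}\lesssim1$ on the unit ball about $x$, then Glaeser's inequality holds:
$$
|\nabla g(x)|^2\lesssim g(x). \tag{4}
$$

Given $s>0$, fix an integer $N>d+2s+1$. An *$s$-symbol* is a function $F$ on $\mathbb R$, smooth away from $0$, with $F(0)=0$ and $|F^{(k)}(t)|\le|t|^{s-k}$ for $t\neq0$ and $0\le k\le N$. If $\operatorname{Re}z=s$, then $|t|^z$ is $C(1+|z|)^N$ times an $s$-symbol. The lemmas of this section also hold in one variable.

**Lemma 1.** *Let $Q$ be a ball of radius $r$ and $b\in C_c^\infty(Q)$. Suppose that $|\partial^\alpha b|\le Wr^{-|\alpha|}$ for $|\alpha|\le N$, and that the real phase $\Psi$ satisfies $|\partial^\alpha\Psi|\lesssim r^{-|\alpha|}$ on $Q$ for $2\le|\alpha|\le N$. Then, for every $x\in Q$,*
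$$\Big|\int e^{i\Psi}b\Big|\lesssim Wr^d(1+r|\nabla\Psi(x)|)^{-N}.$$

*Proof.* Rescale to $r=1$. Write $\Psi$ as its tangent affine function at $x$ plus a remainder, and absorb the remainder into the amplitude. The result is the Fourier transform of a function with $C^N$ norm $O(W)$. ∎

The next lemma replaces the injectivity hypothesis of [LO1]. Its proof follows Yomdin's method of polynomial approximation [Y].

**Lemma 2.** *Let $G:\mathbb R^d\to\mathbb R^d$ be smooth and $0<\varepsilon,\kappa\le1$. For every $v$,*
$$\#\{x\in B_L:\ G(x)=v,\ |\det DG(x)|\ge\kappa\}\le C\kappa^{-\varepsilon}.$$
*Here $C$ depends only on $d,\varepsilon,L$ and a bound for $\|G\|_{C^k(B_{L+2})}$, where $k=k(d,\varepsilon)$. Hence, by the area formula, $\int_E|\det DG|\le C\kappa^{-\varepsilon}|G(E)|$ for measurable $E\subset B_L\cap\{|\det DG|\ge\kappa\}$.*

*Proof.* We may assume that $\kappa$ is small. Cover $B_L$ by $O(\kappa^{-\varepsilon})$ balls $Q$ of radius $\kappa^{\varepsilon/d}$. On $2Q$, a Taylor polynomial $P$ of degree $k-1$ satisfies $\|G-P\|_{C^1}\lesssim\kappa^3$ if $k$ is large enough.

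Let $x\in Q$ be a point being counted, and put $H=DG(x)^{-1}$. Then $\|H\|\lesssim\kappa^{-1}$, so $\|H\,DG-I\|\le1/4$ on $B(x,c\kappa)$. Thus $G$ is injective on this ball, and the counted points are $c\kappa$-separated.

On $\overline B(x,c\kappa/3)$, the map $x'\mapsto x'-H(P(x')-v)$ has derivative of norm at most $1/2$, and it moves $x$ by $O(\kappa^2)$. It therefore has a fixed point there, which is a nondegenerate solution of $P=v$. Distinct $x$ give distinct solutions. By Bézout's theorem there are at most $k^d$ of them. ∎

For analytic data we use uniform finiteness instead [DM]: in a family of sets definable in the o-minimal structure $\mathbb R_{\rm an}$, the number of connected components is bounded. Nondegenerate solutions of $G=v$ are isolated. So, for a definable family of Lipschitz maps $G:B\to\mathbb R^d$, the area formula gives
$$
\int_E|\det DG|\le C|G(E)| \tag{5}
$$
uniformly over the family and over measurable $E\subset B$.

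**Lemma 3.** *Let $M>N$ be an integer and $0<r_0\le1$. Let $g$ be real and smooth with $\|g\|_{C^M(\mathbb R^d)}\lesssim1$, let $F$ be an $s$-symbol, and let $b\in C_c^\infty(B_L)$ satisfy $\|b\|_{C^N}\lesssim1$. Let $U$ be the $r_0$-neighbourhood of $\operatorname{supp}b$, and suppose that $|\partial^\alpha\Psi|\lesssim r_0^{-|\alpha|}$ on $U$ for $2\le|\alpha|\le N$. For $\delta=2^{-j}r_0$, $j\ge0$, put*
$$\Omega_\delta=\{x:\ r_0^M\le|g(x)|\le\delta^{|\alpha|}|\partial^\alpha g(x)|\text{ for some }1\le|\alpha|<M\}.$$
*Then*
$$
\Big|\int e^{i\Psi}F(g)b\Big|\lesssim r_0^{Ms}+\int_U\frac{|g|^s}{(1+r_0|\nabla\Psi|)^N}+\sum_\delta\int_{U\cap\Omega_\delta}\frac{|g|^s}{(1+\delta|\nabla\Psi|)^N}.
$$
*Moreover, $\Omega_\delta$ is covered by $O(1+\log(1/r_0))$ sets of the form*
$$V=\{|u|\le2\delta\gamma,\ \ \gamma\le|\nabla u|\le2\gamma\},\qquad u=\partial^\beta g,\quad|\beta|\le M-2,\quad\gamma\ge r_0^M.$$

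*Proof.* On $\{g\ne0\}$ define
$$r=\min\Big\{r_0,\ |g|^{1/M},\ \min_{1\le|\alpha|<M}|g/\partial^\alpha g|^{1/|\alpha|}\Big\}.$$
If $|x'-x|\le cr(x)$ with $c$ small, Taylor's formula gives
$$|g(x')-g(x)|\le\tfrac12|g(x)|,\qquad|\partial^\alpha g(x')|\lesssim|g(x)|r(x)^{-|\alpha|}\quad(|\alpha|\le M).$$
Hence $r(x')\gtrsim r(x)$. If $r(x')\ge r(x)$ we may interchange the two points, so in all cases $r(x')\approx r(x)$.

There is therefore a partition of unity on $\{g\ne0\}$ subordinate to boundedly overlapping balls $B(x_i,cr(x_i))$, whose derivatives of order $k$ are $O(r(x_i)^{-k})$ [H, §1.4]. By the chain rule, $|\partial^\alpha(F(g))|\lesssim|g|^sr^{-|\alpha|}$ for $|\alpha|\le N$. Applying Lemma 1 on each ball and summing, we bound the integral by
$$C\int_{U\cap\{g\neq0\}}|g|^s(1+r|\nabla\Psi|)^{-N}.$$
The set $\{|g|<r_0^M\}$ contributes $O(r_0^{Ms})$. At any other point, either $r=r_0$, or $\delta/2<r\le\delta$ for some $\delta$ and the point lies in $\Omega_\delta$. This proves the estimate.

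For $x\in\Omega_\delta$, choose $\alpha$ of minimal length in the definition. Write $\alpha=\beta+e_j$ and $u=\partial^\beta g$. Then
$$\delta^{|\beta|}|u(x)|\le|g(x)|\le\delta^{|\beta|+1}|\nabla u(x)|.$$
So $|u|\le\delta|\nabla u|$ and $r_0^M\le|\nabla u|\lesssim1$ at $x$. Splitting dyadically in $|\nabla u|$ gives the cover. ∎

## 3. Proof of Theorem 1(a)–(c)

Extend $\Phi$ to a compactly supported smooth function without changing it near $\overline B$. We may assume that $R$ is large. Let $s\ge1$ and put
$$\Psi=y\cdot x+\lambda\Phi,\qquad r_0=R^{-1/2},\qquad\Gamma_\rho=\{x\in B:|\nabla\Psi(x)|\le R\rho\}.$$
The set $\nabla\Phi(\Gamma_\rho)$ lies in a ball of radius $C\min(\rho,1)$. This is clear if $|\lambda|\approx R$. If $|y|\gg|\lambda|$, it holds because $\Gamma_\rho$ is empty for small $\rho$.

Define $\Omega_\delta$ as in Lemma 3, with $g=K$ and $M=N+1$.

**Lemma 4.** *For $s>1$ and every $\varepsilon>0$,*
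$$\int_{\Gamma_\rho}|K|^s\lesssim\rho^d, \tag{6}$$
$$\int_{\Gamma_\rho\cap\Omega_\delta}|K|^s\lesssim R^\varepsilon\delta^{s+1}\min(\rho,1)^{d-2}. \tag{7}$$
*If $\Phi$ is analytic, both estimates hold for $s\ge1$, with $\varepsilon=0$.*

*Proof.* By Lemma 2 with $G=\nabla\Phi$, the set $\{|K|\approx\kappa\}$ contributes $O(\kappa^{s-1-\varepsilon}\rho^d)$ to (6). Take $\varepsilon<s-1$ and sum over dyadic $\kappa$. In the analytic case use (5).

We prove (7) in three steps.

*Step 1: linear algebra.* Let $\sigma_1\ge\dots\ge\sigma_d$ be the singular values of $H=D^2\Phi$. They are bounded. Put $\Pi=\sigma_2\cdots\sigma_{d-1}$, with $\Pi=1$ if $d=2$. Where $K(x)\ne0$, differentiate the identity
$$K(x')=K(x)\det\big(I+H(x)^{-1}(H(x')-H(x))\big)$$
at $x'=x$. This gives $|\partial^\alpha K|\lesssim|K|\sigma_d^{-|\alpha|}$. Hence $\sigma_d\lesssim\delta$ on $\Omega_\delta$, and so
$$|K|^s\lesssim\delta^s\,\Pi\quad\text{on }\Omega_\delta. \tag{8}$$

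For a function $u$, a set $I$ of $d-2$ indices, and an index $j$, define the map
$$G_{I,j}=\big(u,\ (\partial_i\Phi)_{i\in I},\ x_j\big)$$
into $\mathbb R^d$. We claim that
$$|\nabla u|\,\Pi\lesssim\max_{I,j}|\det DG_{I,j}|. \tag{9}$$
Let $\tau_1\ge\dots\ge\tau_{d-1}$ be the singular values of $H$ restricted to $(\nabla u)^\perp$. The min–max principle gives $\tau_k\ge\sigma_{k+1}$. Write $H_i$ for the rows of $H$. By the Cauchy–Binet formula,
$$\sum_{I,j}|\det DG_{I,j}|^2=\sum_I\Big|\nabla u\wedge\bigwedge_{i\in I}H_i\Big|^2\ge|\nabla u|^2(\tau_1\cdots\tau_{d-2})^2.$$
This proves (9).

*Step 2: smooth phases.* Let $V$ be one of the sets in Lemma 3, with its function $u$ and number $\gamma$, and put $E=V\cap\Omega_\delta\cap\Gamma_\rho$. Split $E$ according to which pair $(I,j)$ attains the maximum in (9). On the corresponding piece,
$$|\det DG_{I,j}|\gtrsim\gamma\Pi\gtrsim\gamma|K|\ge R^{-M}.$$
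Also, $G_{I,j}(E)$ lies in a box of volume $O(\delta\gamma\min(\rho,1)^{d-2})$. Lemma 2 now gives
$$\int_E\Pi\lesssim R^{\varepsilon/2}\,\delta\min(\rho,1)^{d-2}.$$
Sum over the $O(\log R)$ sets $V$ and use (8).

*Step 3: analytic phases.* We may assume $K\not\equiv0$. Put $\Omega=\Omega_\delta\cap B$ and $u=\operatorname{dist}(\cdot,\mathbb R^d\setminus\Omega)$. These form a definable family with parameters $(\delta,r_0)$. The boundary of a definable set is null, so $|\nabla u|=1$ almost everywhere on $\Omega$.

We claim that $u\lesssim\delta$. Choose $m\ge M$ such that $\sum_{|\alpha|<m}|\partial^\alpha K|\gtrsim1$ on $\overline B$. If $Q\subset\Omega$ is a closed ball of radius $t$, then (3) gives
$$\sum_{|\alpha|<m}t^{|\alpha|}\sup_Q|\partial^\alpha K|\lesssim\sup_Q|K|+t^m.$$
The left side is $\gtrsim t^{m-1}$. So the last term can be absorbed when $t\le t_0$, where $t_0$ depends on $\Phi$ and $M$. At a maximum point of $|K|$ on $Q$, the definition of $\Omega_\delta$ then gives $0<|K|\lesssim(\delta/t)^{|\alpha|}|K|$ for some $\alpha\neq0$. Hence $t\lesssim\delta$. If $t>t_0$, apply this to a subball of radius $t_0$ and use $t\le1$. The claim follows.

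Thus $G_{I,j}(\Omega\cap\Gamma_\rho)$ has measure $O(\delta\min(\rho,1)^{d-2})$. Now (5), (8) and (9) give (7) with $\varepsilon=0$. ∎

*Proof of Theorem 1(a), (b).* Let $s=\operatorname{Re}z$. Lemma 3 applies, and $U\subset B$ for large $R$. On $B$ we have
$$(1+\delta|\nabla\Psi|)^{-N}\lesssim\sum_{k\ge0}2^{-kN}\mathbf 1_{\Gamma_{2^k/(R\delta)}}.$$
By Lemmas 3 and 4, the integral in (1) is therefore at most $C(1+|z|)^N$ times
$$R^{-d/2}+R^\varepsilon\sum_{\delta\le R^{-1/2}}\delta^{s+1}\min\big(1,(R\delta)^{-1}\big)^{d-2}.$$
The sum is geometric on each side of $\delta=R^{-1}$. It is
$$O\big(R^{-s-1}+R^{-(d+s-1)/2}\big),$$
with an extra factor $\log R$ when $s=d-3$.

If $s>s_d$, both decay exponents exceed $d/2$, and a small $\varepsilon$ gives (a). In the analytic case take $\varepsilon=0$. Since $s_d=d-3$ only for $d=4$, we obtain (b). ∎

*Proof of Theorem 1(c).* Let $w=K^s$, where $s=2$, or $s=1$ in the analytic case. Take a partition of unity adapted to boundedly overlapping balls $Q$ of radius $r_0$. Since $w$ is smooth, (3) gives
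$$r_0^{|\alpha|}\sup_Q|\partial^\alpha w|\lesssim r_0^{-d}\int_Q|w|+r_0^N\qquad(|\alpha|\le N).$$
By Lemma 1, the integral in (1) is at most
$$C\int_B|K|^s(1+r_0|\nabla\Psi|)^{-N}+Cr_0^N.$$
This is $O(R^{-d/2})$ by (6). ∎

## 4. Sections of convex functions

For a smooth convex $\Phi$ on $\mathbb R^d$, put
$$D(x,w)=\Phi(w)-\Phi(x)-\nabla\Phi(x)\cdot(w-x),\qquad S(x,h)=\{w:D(x,w)\le h\},$$
$$\Delta(x,w)=\Phi(x)+\Phi(w)-2\Phi\big(\tfrac{x+w}2\big).$$
Convexity gives
$$\Delta(x,w)\le D(x,w)\le(\nabla\Phi(w)-\nabla\Phi(x))\cdot(w-x). \tag{10}$$
The geometry of the sections $S(x,h)$ in the finite type case goes back to [BNW] and [CDMM]. We need a uniform version that also applies to flat functions.

Let $Y\subset\overline B$ be nonempty and compact, and let $m\ge3$. We say that $(\Phi,Y)$ has *type $m$ with constant $C_0$* if:

- $|\nabla\Phi|\le C_0$ on $Y$;
- $|\partial^\alpha\Phi|\le C_0$ on $\mathbb R^d$ for $2\le|\alpha|\le m$;
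- $\Delta(x,w)\ge C_0^{-1}\min(|x-w|^m,|x-w|^2)$ for $x\in Y$ and $w\in\mathbb R^d$.

**Lemma 5.** *Let $\Phi$ be smooth and convex near $\overline B$.*

*(i) If $\Phi$ is of finite type, then $\Phi|_{\overline B}$ has a smooth convex extension to $\mathbb R^d$ such that $(\Phi,\overline B)$ has type $m$ for all large $m$.*

*(ii) Let $0<\varepsilon,\kappa\le1$ and $m\ge2+3/\varepsilon$. Let $Q$ be a closed ball of radius $r=\kappa^\varepsilon/2$, and suppose that $Y=Q\cap\overline B\cap\{K\ge\kappa\}$ is nonempty. Then there is a smooth convex $\Phi_Q$ on $\mathbb R^d$, agreeing with $\Phi$ to infinite order on $Q\cap\overline B$, such that $(\Phi_Q,Y)$ has type $m$ with constant independent of $\kappa$ and $Q$.*

Localization to scale $\kappa^\varepsilon$ is also used in [Li].

*Proof.* Choose a smooth radial convex function $\Xi$ that vanishes on $\overline B$, has positive definite Hessian outside $\overline B$, and equals $|x|^2$ plus a constant for $|x|\ge2$. Replace $\Phi$ by $\chi\Phi+C\Xi$, where $\chi$ is a cutoff equal to $1$ near $\overline B$ and $C$ is large. Then $\Phi$ is convex on $\mathbb R^d$, and its Hessian is constant and positive definite for $|x|\ge2$.

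For $x\in\overline B$ and $|e|=1$,
$$\Delta(x,x+\rho e)=\int_0^\rho\min(t,\rho-t)\,\partial_e^2\Phi(x+te)\,dt. \tag{11}$$
This is nondecreasing in $\rho$, and it is $\gtrsim\rho^2$ for $\rho\ge10$. Both properties persist when a convex function is added to $\Phi$. So in each part it suffices to prove $\Delta\gtrsim\rho^m$ for $\rho$ below a fixed constant.

(i) By compactness, $\sum_{k=2}^m|\partial_e^k\Phi(x)|\gtrsim1$ for large $m$. Apply (3), with order $m-1$, to $t\mapsto\partial_e^2\Phi(x+\rho te)$. This gives
$$\rho^{m-2}\lesssim\int_{1/3}^{2/3}\partial_e^2\Phi(x+\rho te)\,dt+\rho^{m-1}.$$
For small $\rho$, absorb the last term and use (11).

(ii) Let $x_Q$ be the centre of $Q$, and set
$$\Phi_Q(x)=\Phi(x)+\int_r^1t^{m-1}\,\Xi\Big(\frac{x-x_Q}t\Big)\,dt.$$
The added term is convex and vanishes on $Q$. Its derivatives of orders $2,\dots,m$ are uniformly bounded; for order $m$, use that $D^m\Xi$ is supported in $1\le|x|\le2$. At distance $\sigma\in[4r,2]$ from $x_Q$, its Hessian is $\gtrsim\sigma^{m-2}I$, as one sees from the range $\sigma/4\le t\le\sigma/2$.

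Let $x\in Y$. If $15r\le\rho\le1$, the middle third of the integral (11) for $\Phi_Q$ gives $\Delta\gtrsim\rho^m$. Suppose instead that $\rho\le\min(15r,1)$. Since $K(x)\ge\kappa$, we have $D^2\Phi\gtrsim\kappa I$ on $B(x,c\kappa)$. Therefore
$$\Delta\gtrsim\kappa\min(\rho,\kappa)^2\ge\kappa^3\rho^2\gtrsim\rho^{2+3/\varepsilon}\ge\rho^m.\qquad∎$$

We now work under one of two hypotheses.

**(T)** $(\Phi,Y)$ has type $m$. Constants may depend on $d,m,C_0$.

**(P)** $\Phi$ is a convex polynomial of degree less than $m$, $K\not\equiv0$, and $Y\subset\mathbb R^d$ is any nonempty compact set. Constants may depend only on $d,m$.

In both cases $\Phi$ grows at least quadratically, so all sections are compact and $\nabla\Phi$ maps onto $\mathbb R^d$. Under (T) the growth follows from (10). Under (P), take $x$ with $K(x)>0$. Since $D(x,x+te)$ increases for $t\ge0$, (3) gives $t^2\partial_e^2\Phi(x)\lesssim D(x,x+te)$.

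**Lemma 6.** *Assume (T) or (P).*

*(i) If $S=S(x,h)$ meets $Y$, there is an invertible linear map $T$ such that $\Phi_S(u)=h^{-1}D(x,x+Tu)$ satisfies*
$$B_c\subset\{\Phi_S\le1\}\subset\overline B_{2d},\qquad\|\Phi_S\|_{C^2(B_L)}\le C_L.$$
*Also $\|\Phi_S\|_{C^m(B_L)}\le C_L$, provided in case (T) that $h\lesssim1$.*

*(ii) For $x\in Y$ and $L\ge1$, we have $S(x,Lh)-x\subset CL^{1/2}(S(x,h)-x)$.*

*(iii) There is a constant $A\ge1$ such that, for all $h>0$ and $x,x'\in Y$,*
$$S(x,h)\cap S(x',h)\ne\emptyset\quad\Longrightarrow\quad S(x',h)\subset S(x,Ah).$$

*Proof.* (i) By John's theorem, choose $T$ so that $T^{-1}(S-x)$ contains a unit ball and lies in the concentric ball of radius $d$. On that unit ball $0\le\Phi_S\le1$. Under (P), the derivative bounds follow from (3).

Under (T), take $x'\in S\cap Y$. For $w\in S$ we have $\Delta(x',w)\le2h$, because $\Delta$ is unchanged when $\Phi$ is replaced by $D(x,\cdot)$. Hence $\|T\|\lesssim\max(h^{1/m},h^{1/2})$. So $D^m\Phi_S$ is bounded when $h\lesssim1$, and $D^2\Phi_S$ is bounded when $h\ge1$. Apply (3) again.

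Finally, $\Phi_S$ and its gradient vanish at $0$. Thus $\Phi_S(u)\lesssim|u|^2$ on $\overline B_{2d}$, which gives the inner ball.

(ii) Apply the last inequality to $S(x,Lh)$. For $w$ in that section and $0\le t\le1$, it gives $D(x,x+t(w-x))\lesssim t^2Lh$.

(iii) Let $v\in S(x,h)$ and $w\in\mathbb R^d$, and put $H=\max(h,D(x,w))$. We have
$$D(x,w)-D(v,w)=D(x,v)+(\nabla\Phi(v)-\nabla\Phi(x))\cdot(w-v).$$
Normalize $S(x,H)$ by (i). At the point corresponding to $v$, the normalized function is at most $h/H$, so by (4) its gradient is $O(\sqrt{h/H})$. Hence
$$|D(x,w)-D(v,w)|\le h+C\sqrt{hH}.$$
It follows that $h+D(x,w)\approx h+D(v,w)$. If also $v\in S(x',h)$, the same holds with $x'$ in place of $x$. This proves (iii). ∎

## 5. Proof of Theorem 2(a), (b)

Nonnegativity of $K$ improves the estimate for a nonstationary phase.

**Lemma 7.** *Let $s>0$ and $0<\eta\le1/N$. There is $m_1=m_1(d,s,\eta)$ with the following property. Suppose that $g\ge0$, $\Psi$ and $b$ are smooth and bounded in $C^{m_1}(B_{L+1})$, that $b\in C_c^\infty(B_L)$, and that $|\nabla\Psi|\gtrsim1$ on $\operatorname{supp}b$. Then, for every $s$-symbol $F$ and every $\mu\ge1$,*
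$$\Big|\int e^{i\mu\Psi}F(g)b\Big|\lesssim\mu^{-1-2s+\eta}.$$

*Proof.* After a partition of unity, take $\Psi$ as one coordinate and freeze the others. This reduces the problem to one variable $t$ and the phase $\mu t$. Multiplying $g$ by a nonnegative cutoff, we may assume that it is defined and nonnegative on $\mathbb R$.

Apply Lemma 3 with $r_0=\mu^{-\eta}$ and with $M$ so large that $\eta Ms\ge1+2s$. Its first two terms are $O(\mu^{-1-2s})$.

On $\Omega_\delta$ we have $g\lesssim\delta^2$. This is immediate if the defining inequality holds for some $\alpha\ge2$, and it follows from (4) if $\alpha=1$. By Lemma 2 with $G=u$ and $\varepsilon=1/(2M)$, each covering set $V$ satisfies $|V\cap U|\lesssim r_0^{-1/2}\delta$. Hence $|\Omega_\delta\cap U|\lesssim\mu^\eta\delta$. The last term in Lemma 3 is therefore at most
$$C\mu^\eta\sum_\delta\delta^{1+2s}(1+\mu\delta)^{-N}\lesssim\mu^{-1-2s+\eta}.\qquad∎$$

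From now on, $\chi:\mathbb R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

**Proposition 8.** *Let $s\ge1/2$ and $s>(d-2)/4$. There is $m_0=m_0(d,s)$ with the following property. Suppose that $(\Phi,Y)$ has type $m\ge m_0$, that $F$ is an $s$-symbol, that $b\in C_c^\infty(B)$, and that $F(K)b$ vanishes off $Y$. Then*
$$\Big|\int e^{i(y\cdot x+\lambda\Phi)}F(K)b\Big|\le C(d,s,m,C_0)\,\|b\|_{C^{m_0}}R^{-d/2}.$$

*Proof.* Choose $0<\eta\le1/N$ with $1+2s-\eta>d/2$, and put $m_0=m_1+2$. Normalize $\|b\|_{C^{m_0}}=1$. If $|y|\gg|\lambda|$, apply Lemma 7 with $\mu=R$.

Otherwise $|\lambda|\approx R$. Choose $x_0$ with $\nabla\Phi(x_0)=-y/\lambda$. By (10), $|x_0|\lesssim1$. Up to an additive constant, the phase is $\lambda D(x_0,\cdot)$.

Put $h_j=2^j/|\lambda|$, and decompose the integral using the cutoffs
$$\chi\big(D(x_0,\cdot)/h_0\big),\qquad\chi\big(D(x_0,\cdot)/h_j\big)-\chi\big(2D(x_0,\cdot)/h_j\big)\quad(j\ge1).$$
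If the $j$th piece is nonzero, then $h_j\lesssim1$ and $S=S(x_0,2h_j)$ meets $Y$. Substitute $x=x_0+Tu$ as in Lemma 6. The phase becomes $\pm2^{j+1}\Phi_S$, and
$$K=\gamma g,\qquad g=\det D^2\Phi_S\ge0,\qquad\gamma=(2h_j)^d|\det T|^{-2}.$$
Since $D^2\Phi$ is bounded, $S$ contains a ball of radius $ch_j^{1/2}$. Thus $\gamma\lesssim1$, and
$$|\det T|\,\gamma^s\lesssim|\det T|\,\gamma^{1/2}\approx h_j^{d/2}.$$

The function $\gamma^{-s}F(\gamma\,\cdot)$ is an $s$-symbol. The rescaled amplitude has bounded $C^{m_1}$ norm, since $\|T\|\lesssim1$. For $j\ge1$ it is supported where $1/4\le\Phi_S\le1$. There $|\nabla\Phi_S|\gtrsim1$, because $u\cdot\nabla\Phi_S(u)\ge\Phi_S(u)$.

By Lemma 7, or trivially when $j=0$, the $j$th piece is at most
$$Ch_j^{d/2}2^{-j(1+2s-\eta)}=C|\lambda|^{-d/2}2^{-j(1+2s-\eta-d/2)}.$$
These bounds are summable in $j$. ∎

Theorem 2(b) follows from Lemma 5(i) and Proposition 8 with $s=1/2$.

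For Theorem 2(a), multiply $\Phi$ by a constant so that $K\le1$ on $\overline B$, and choose $s$ with $s_d/2<s<\operatorname{Re}z$. For $0<t\le1$ write $t^z=\sum_\kappa F_\kappa(t)$, a smooth decomposition over dyadic $\kappa\le1$ with $F_\kappa$ supported in $[\kappa,4\kappa]$. Each $F_\kappa$ is $C(1+|z|)^N\kappa^{\operatorname{Re}z-s}$ times an $s$-symbol.

For each $\kappa$, split $\psi$ into $O(\kappa^{-d\varepsilon})$ pieces supported in balls of radius $\kappa^\varepsilon/2$, each with $C^{m_0}$ norm $O(\kappa^{-m_0\varepsilon})$. Apply Lemma 5(ii) and Proposition 8 to each piece. The total is at most
$$C_\varepsilon(1+|z|)^NR^{-d/2}\sum_\kappa\kappa^{\operatorname{Re}z-s-(d+m_0)\varepsilon}.$$
Since $m_0$ does not depend on $\varepsilon$, the series converges for small $\varepsilon$. ∎

## 6. Proof of Theorem 3

**Proposition 9.** *Assume (T) or (P), with $m\ge d+1$. For Schwartz functions $f$ and $p=2(d+2)/(d+4)$,*
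$$\int_Y|\widehat f(w,\Phi(w))|^2K(w)^{\frac1{d+2}}\,dw\lesssim\|f\|_p^2.$$

*Proof.* Put $\theta=2/(d+2)$ and $\beta=d\theta/2=d/(d+2)$.

*Step 1: coverings.* With $A$ from Lemma 6(iii), let
$$h_0=1+\max_{x,w\in Y}D(x,w),\qquad h_j=(2A)^{-j}h_0.$$
Under (T) we have $h_0\lesssim1$.

Let $X_j\subset Y$ be a maximal set for which the sections $S(x,h_j)$, $x\in X_j$, are disjoint. It is finite, and $X_0$ is a single point. By maximality and Lemma 6(iii),
$$\text{for each }x'\in Y\text{ there is }x\in X_j\text{ with }S(x',h_j)\subset S(x,Ah_j). \tag{12}$$

Fix $j$ and write $h=h_j$. For $x\in X_j$, let $T_x$ normalize $S(x,h)$ as in Lemma 6(i), and put
$$\chi_x=\chi\Big(\frac{D(x,\cdot)}{Ah}\Big),\qquad c_x=\max_{S(x,2Ah)}K.$$
The dependence on $j$ is suppressed. By Lemma 6(i) and (ii),
$$c_x^{1/2}|\det T_x|\lesssim h^{d/2}. \tag{13}$$

Order $X_j$ so that $c_x$ is nonincreasing, and define
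$$\widetilde\chi_x=\chi_x\prod_{x'\prec x}(1-\chi_{x'}).$$
These functions are nonnegative, and their sum is at most $1$.

Suppose that $S(x,2Ah)$ meets $S(x',2Ah)$. Then each of the two sets lies in the section of height $2A^2h$ about the other centre. Consequently $|S(x,h)|\approx|S(x',h)|$ and $\|T_{x'}^{-1}T_x\|\lesssim1$. By disjointness, each $x$ has only $O(1)$ such neighbours $x'$. It follows that $\widetilde\chi_x(x+T_x\,\cdot)$ has uniformly bounded support and $C^m$ norm.

*Step 2: monotone majorants.* For $0\le\operatorname{Re}\zeta\le1$, define
$$a_j^{[\zeta]}=\sum_{x\in X_j}c_x^{\zeta/2}\,\widetilde\chi_x,\qquad a_j=a_j^{[\theta]},$$
where terms with $c_x=0$ are omitted.

If $\chi_x(w)=1$, then $\sum_{x'\preceq x}\widetilde\chi_{x'}(w)=1$, so the ordering gives $a_j(w)\ge c_x^{\theta/2}$. On the other hand, if $a_{j+1}(w)>0$, then $a_{j+1}(w)\le c_{x'}^{\theta/2}$ for some $x'\in X_{j+1}$ with
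$$w\in S(x',2Ah_{j+1})=S(x',h_j).$$
For the point $x\in X_j$ given by (12), we have $\chi_x(w)=1$ and $c_x\ge c_{x'}$. Thus $a_{j+1}\le a_j$. Similarly, (12) shows that each $w\in Y$ has some $x\in X_j$ with $\chi_x(w)=1$ and $c_x\ge K(w)$. Hence
$$K^{\frac1{d+2}}\mathbf 1_Y\le a_{j+1}\le a_j\qquad(j\ge0). \tag{14}$$

*Step 3: a dispersive estimate.* Let $P_j(t)$ be the Fourier multiplier on $\mathbb R^d$ with symbol $a_je^{it\Phi}$. We claim that
$$\|P_j(t)\|_{p\to p'}\lesssim|t|^{-\beta}(h_j|t|)^{-\beta}\qquad\text{if }0<h_j|t|\le2A. \tag{15}$$

Let $\operatorname{Re}\zeta=1$ and $y\in\mathbb R^d$, and choose $x_0$ with $\nabla\Phi(x_0)=-y/t$. Put
$$v_x=T_x^{\mathsf T}(\nabla\Phi(x)-\nabla\Phi(x_0)).$$
In the coordinates $w=x+T_xu$, the phase $y\cdot w+t\Phi(w)$ equals $tv_x\cdot u+th\,\Phi_{S(x,h)}(u)$ plus a constant. The second term is bounded in $C^{d+1}$ and may be absorbed into the amplitude. Using (13), we get
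$$\Big|\int e^{i(y\cdot w+t\Phi(w))}a_j^{[\zeta]}(w)\,dw\Big|\lesssim h^{d/2}\sum_{x\in X_j}(1+|t||v_x|)^{-d-1}. \tag{16}$$

If $D(x,x_0)=Lh$ with $L\ge1$, then $|T_x^{-1}(x_0-x)|\lesssim L^{1/2}$ by Lemma 6(ii). So (10) gives
$$|v_x|\gtrsim L^{1/2}h.$$

Next, for $L\ge1$ there are only $O(L^{d/2})$ points $x\in X_j$ with $D(x,x_0)\le Lh$. To see this, fix one such point $x_1$. The sections $S(x,Lh)$ all contain $x_0$, so the disjoint sets $S(x,h)$ lie in $S(x_1,ALh)$. Moreover, by Lemma 6(ii) and (iii),
$$|S(x_1,ALh)|\lesssim|S(x_1,Lh)|\le|S(x,ALh)|\lesssim L^{d/2}|S(x,h)|.$$

The right side of (16) is therefore at most
$$Ch^{d/2}\sum_{k\ge0}2^{kd}(1+2^kh|t|)^{-d-1}\lesssim h^{d/2}(h|t|)^{-d}.$$
This is an $L^1\to L^\infty$ bound for the multiplier $a_j^{[\zeta]}e^{it\Phi}$. For $\operatorname{Re}\zeta=0$ we have $|a_j^{[\zeta]}|\le1$, which gives an $L^2\to L^2$ bound. Stein's interpolation theorem at $\zeta=\theta$ proves (15).

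For $j=0$ the sum in (16) has one term, so the same argument gives
$$\|P_0(t)\|_{p\to p'}\lesssim h_0^\beta\le|t|^{-\beta}\qquad\text{if }0<h_0|t|\le1. \tag{17}$$

*Step 4: telescoping.* Choose a Schwartz function $\nu\ge0$ on $\mathbb R$ such that $\omega(t)=\int\nu(\tau)e^{it\tau}d\tau$ is supported in $[-1,1]$ and $\omega(0)=1$. Put
$$\nu_j(w,\tau)=h_j^{-1}\nu\Big(\frac{\tau-\Phi(w)}{h_j}\Big),\qquad W_J=a_0\nu_0+\sum_{j=0}^{J-1}a_j(\nu_{j+1}-\nu_j).$$
Summation by parts and (14) give
$$W_J=a_J\nu_J+\sum_{j=0}^{J-1}(a_j-a_{j+1})\nu_{j+1}\ \ge\ K^{\frac1{d+2}}\mathbf 1_Y\,\nu_J. \tag{18}$$

By Plancherel's theorem,
$$\int W_J|\widehat f|^2=c\iint\big\langle P(t-t')f(\cdot,t'),f(\cdot,t)\big\rangle\,dt\,dt',$$
where
$$P(t)=\omega(h_0t)P_0(t)+\sum_{j=0}^{J-1}\big(\omega(h_{j+1}t)-\omega(h_jt)\big)P_j(t).$$
The $j$th coefficient in the sum is $O(h_j|t|)$, and it vanishes unless $h_j|t|\le2A$. Since $\beta<1$, (15) and (17) yield
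$$\|P(t)\|_{p\to p'}\lesssim|t|^{-\beta}\Big(1+\sum_{h_j|t|\le2A}(h_j|t|)^{1-\beta}\Big)\lesssim|t|^{-\beta},$$
uniformly in $J$.

We have $1-\beta=1/p-1/p'$. The Hardy–Littlewood–Sobolev inequality in $t$ therefore gives $\int W_J|\widehat f|^2\lesssim\|f\|_p^2$. Use (18) and let $J\to\infty$. ∎

Theorem 3(a) follows from Lemma 5(i). For (b) there is nothing to prove if $K\equiv0$. Otherwise apply Proposition 9 under (P) with $Y=\overline B_L$, and let $L\to\infty$.

For (c), normalize $K\le1$. Cover $B\cap\{\kappa\le K\le2\kappa\}$ by $O(\kappa^{-d\varepsilon'})$ balls of radius $\kappa^{\varepsilon'}/2$. By Lemma 5(ii) and Proposition 9, this set contributes $O(\kappa^{\varepsilon-d\varepsilon'})\|f\|_p^2$. Choose $\varepsilon'<\min(1,\varepsilon/d)$ and sum over dyadic $\kappa$. ∎

## 7. Sharpness

We prove Theorems 1(d) and 2(c). Take $y=0$, a radial phase $\Phi(x)=\varphi(r)$ with $r=|x|$, and a radial cutoff. Then
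$$K=\varphi''\,(\varphi'/r)^{d-1}.$$
A dilation moves each example below into $B$.

We use Erdélyi's formula [E]. For $b\in C_c^\infty(\mathbb R)$ with $b(0)\ne0$, $\operatorname{Re}a>-1$ and an integer $k\ge1$,
$$\int_0^\infty e^{\pm i\lambda t^k}t^ab(t)\,dt\sim\frac{b(0)}k\,\Gamma\Big(\frac{a+1}k\Big)e^{\pm\frac{i\pi(a+1)}{2k}}\lambda^{-\frac{a+1}k}\qquad(\lambda\to+\infty).$$
Write $s=\operatorname{Re}z$, and let $I$ be the integral in (1) with $w=|K|^z$.

1. Let $\varphi=(r^2-1)^2$, localized near $r=1$. With $t=r^2-1$, the phase is $t^2$ and the weight is $|t|^{(d-1)z}$ times a smooth nonvanishing function. Thus $|I|\approx\lambda^{-((d-1)s+1)/2}$, and (1) fails if $s<1$.

2. Let $\varphi=r^4/12-r^2/2$, localized near $r=1$. Here $\varphi'(1)\ne0$ and $\varphi''=r^2-1$. With $t=\varphi(r)-\varphi(1)$, the phase is linear and the weight is $|t|^z$ times a smooth nonvanishing function. Adding the contributions of $t>0$ and $t<0$ produces the factor $2\cos(\pi(z+1)/2)$, which vanishes only at even integers. For all other $z$ we have $|I|\approx\lambda^{-1-s}$, and (1) fails if $s<d/2-1$.

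3. Let $\varphi=r^4$, localized near $0$. Then $\Phi$ is convex and $K=cr^{2d}$. Thus $|I|\approx\lambda^{-d(2s+1)/4}$, and (1) fails if $s<1/2$.

4. Let $\varphi=r^2/2-r^4/6+r^6/30$, localized near $r=1$. Then $\varphi''=(r^2-1)^2$ and $\varphi'>0$ for $r>0$, so $\Phi$ is convex. The computation in example 2 applies with $2z$ in place of $z$. For noninteger $z$ it gives $|I|\approx\lambda^{-1-2s}$, and (1) fails if $s<(d-2)/4$.

Examples 1 and 2 prove Theorem 1(d), and examples 3 and 4 prove Theorem 2(c). The mechanism in examples 2 and 4, a singularity of the weight along a hyperplane section, is the one behind the counterexample of [CDMM]. ∎
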